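# Decoupling modulo the eigenvalue and discrete restriction to the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the diagonal ($l^p\to L^p$) form of Bourgain's discrete restriction conjecture for the sphere, at the critical exponent $p=\frac{2n}{n-2}$ and in every dimension, for eigenvalues with small radical. Dyadic radii are an example. For $n\ge5$ it follows that these spheres have the Hardy–Littlewood majorant property for all $p\ge 2$. The proof reduces the sphere modulo the eigenvalue, where it becomes a cone, and decouples this cone over the $\ell$-adic numbers.

## 1. The Diagonal Restriction Theorem

Let $n\ge 3$, let $\lambda=N^2\ge2$ be an integer, and put
$$\mathcal F_\lambda=\{\xi\in\mathbb Z^n:\ \xi\cdot\xi=\lambda\},\qquad p_n=\frac{2n}{n-2}.$$
Given coefficients $a_\xi\in\mathbb C$ and a set $X\subset\mathcal F_\lambda$, write
$$F_X(x)=\sum_{\xi\in X}a_\xi e(\xi\cdot x),\qquad x\in\mathbb T^n,$$
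where $e(t)=e^{2\pi it}$. The functions $F=F_{\mathcal F_\lambda}$ are the Laplace eigenfunctions of the torus. It is classical that $\#\mathcal F_\lambda\lesssim_\epsilon N^{n-2+\epsilon}$, and that $\#\mathcal F_\lambda\sim N^{n-2}$ when $n\ge5$ (see [Gro]).

The following conjecture was made in [Bo] and is restated in [BD2].

**Conjecture 1.1.** $\|F\|_{p_n}\lesssim_\epsilon N^\epsilon\|a\|_2$ for each $\epsilon>0$.

By Hölder's inequality it implies the diagonal estimate $\|F\|_{p_n}\lesssim_\epsilon N^{\frac{n-2}{n}+\epsilon}\|a\|_{p_n}$. The two estimates agree when the $|a_\xi|$ are comparable to each other and $n\ge5$. Our main result is the diagonal estimate, with a loss that depends only on $\operatorname{rad}(\lambda)$, the product of the primes dividing $\lambda$.

**Theorem 1.2.** *For each $n\ge3$ and $\epsilon>0$ there is $A=A(n,\epsilon)$ such that, for all $\lambda$ and all coefficients,*
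$$\|F\|_{L^{p_n}(\mathbb T^n)}\le \operatorname{rad}(\lambda)^A\,N^{\frac{n-2}{n}+\epsilon}\,\|a\|_{p_n}.$$

The total loss is $N^{o(1)}$ whenever $\operatorname{rad}(\lambda)=\lambda^{o(1)}$. This covers $N=2^k$, integers composed of a fixed set of primes, and factorials. For $n\ge5$ the constant sequence shows that $\frac{n-2}{n}$ cannot be lowered, and that square root cancellation fails beyond $p_n$.

Bourgain and Demeter [BD1], [BD2] proved the $L^p$ bounds predicted by Conjecture 1.1 for $p\le\frac{2(n+1)}{n-1}$ and, when $n\ge4$, for $p\ge\frac{2(n-1)}{n-3}$. Interpolating these two results loses $N^{1/(2n)}$ at $p_n$. Pezzi [Pe] removed the factor $N^\epsilon$ for $n\ge5$ and $p>\frac{2n}{n-4}$. The two-dimensional problem is treated in [ZZ] by means of Vojta's inequality. For $n\ge5$ we know of no published estimate at $p_n$ without a power loss, even for arbitrary bounded coefficients and a thin sequence of eigenvalues.

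We do not prove Conjecture 1.1. Theorem 1.2 falls short of it in two ways: it restricts $\lambda$, and it has $\|a\|_{p_n}$ in place of $\|a\|_2$. Remark 8.2 explains where each restriction comes from.

Over $\mathbb R$ the sphere has $n-1$ curved directions, which is why decoupling stops at $\frac{2(n+1)}{n-1}$. Modulo $\lambda$ its equation reads $\xi\cdot\xi\equiv0$. This is a cone, and the critical decoupling exponent of a cone in $n$ variables is exactly $p_n$. Theorem 1.2 will follow from the next inequality.

**Theorem 1.3.** *Let $q^2\mid\lambda$, and let $X\subset\mathcal F_\lambda$ consist of primitive vectors. There is a partition $\mathcal Y$ of $X$ such that $q^2$ divides $(\xi-\xi')\cdot(\xi-\xi')$ whenever $\xi,\xi'$ lie in the same class, and*
$$\|F_X\|_{p_n}\le\operatorname{rad}(q)^{A}\,q^{\frac{n-2}{n}+\epsilon}\Big(\sum_{Y\in\mathcal Y}\|F_Y\|_{p_n}^{p_n}\Big)^{1/p_n},\qquad A=A(n,\epsilon).$$

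The analytic input is $l^p$ decoupling for $\ell$-adic paraboloids of arbitrary Witt index, with control of the dependence on the prime $\ell$. Its real counterpart is due to Bourgain and Demeter [BD3]. We give a complete proof in Sections 3–6, following their scheme. It combines the Bourgain–Guth argument [BG], Guth's proof [Gu] of the multilinear Kakeya inequality of [BCT], and the ball inflation iteration of [BD4]. Section 7 adapts the passage from the paraboloid to the cone in [BD2].

Non-archimedean decoupling has been developed in [Li], [JL] and [Jo]. Congruences modulo varying primes were recently used for the discrete paraboloid by Wei [We]. Here the primes that matter are those dividing $\lambda$.

## 2. Two applications

### 2.1. The majorant property

Unless $p$ is an even integer, decreasing the moduli of the coefficients of an exponential sum can increase its $L^p$ norm. For general frequency sets the increase can be a power of the length, as Green and Ruzsa showed for $p=3$ in [GR]. This does not happen for our spheres.

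**Corollary 2.1.** *Let $n\ge5$, $2\le p\le\infty$ and $|a_\xi|\le1$. Then, with $A=A(n,\epsilon)$,*
$$\|F\|_p\le\operatorname{rad}(\lambda)^AN^\epsilon\,\Big\|\sum_{\xi\in\mathcal F_\lambda}e(\xi\cdot x)\Big\|_p .$$

**Proof.** Up to the stated loss, Theorem 1.2 gives $\|F\|_{p_n}\lesssim N^{\frac{n-2}2}$. Also $\|F\|_\infty\lesssim N^{n-2}$. By Hölder's inequality, $\|F\|_p\lesssim N^{\frac{n-2}2}+N^{n-2-\frac np}$ with the same loss.

The norm of the constant sum dominates both terms. For the first, use Parseval's identity. For the second, integrate over a ball of radius $c/N$ about the origin. ∎

### 2.2. Eigenfunctions with spread out coefficients

Let $\rho=N^{2-n}\|a\|_2^2/\|a\|_\infty^2$. Since $\|a\|_{p_n}\le\|a\|_2^{1-2/n}\|a\|_\infty^{2/n}$, Theorem 1.2 gives
$$\|F\|_{p_n}\le\operatorname{rad}(\lambda)^AN^\epsilon\rho^{-1/n}\|F\|_2 .$$
So for small radical, Conjecture 1.1 holds whenever $\rho\ge N^{-o(1)}$, whatever the phases of the coefficients. By Hölder's inequality, such an eigenfunction has at most a proportion $N^{o(1)}|E|^{2/n}$ of its $L^2$ mass on any measurable set $E\subset\mathbb T^n$.

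## 3. Fourier projections over $\mathbb Q_\ell$

Let $\ell$ be a prime, $\mathbb K=\mathbb Q_\ell$ and $\mathcal O=\mathbb Z_\ell$. From now on $|\cdot|$, applied to an element of $\mathbb K^m$, is the maximum of the $\ell$-adic absolute values of its coordinates. The Fourier transform is defined using $\chi(y)=e(\{y\})$, where $\{y\}$ is the $\ell$-adic fractional part. Functions on $\mathbb K^m$ are locally constant and compactly supported.

Since $\ell\ge2$, we may write all constants as powers of $\ell$. The exponents denoted by $A$ or $O(1)$ never depend on $\ell$ or on the scale $k$, and they may change from line to line.

A *lattice* is a compact open $\mathcal O$-submodule $\Lambda\subset\mathbb K^m$. Its dual is denoted by $\Lambda^*$. The Fourier restriction of $f$ to a coset $\theta=\xi+\Lambda$ is
$$f_\theta(x)=\operatorname{avg}_{y\in\Lambda^*}f(x-y)\chi(\xi\cdot y).$$
Thus $f\mapsto f_\theta$ is a contraction on every $L^p$, and $|f_\theta|$ is invariant under translation by $\Lambda^*$.

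Multiplying $f$ by the indicator of a ball of radius $\ell^r$ enlarges its Fourier support by at most $\ell^{-r}$. In particular, Fourier restrictions to disjoint unions of balls of radius $\ell^{-r}$ are orthogonal on each ball of radius at least $\ell^r$.

**Lemma 3.1.** *Let $p\ge2$, and suppose $\hat f$ is supported in $J$ cosets $\theta$ of a lattice. Then*
$$\Big(\sum_\theta\|f_\theta\|_p^p\Big)^{1/p}\le\|f\|_p\le J^{1-\frac2p}\Big(\sum_\theta\|f_\theta\|_p^p\Big)^{1/p}.$$

**Proof.** Interpolate the operators $f\mapsto(f_\theta)_\theta$ and $(h^\theta)_\theta\mapsto\sum_\theta(h^\theta)_\theta$ between $p=2$ and $p=\infty$. ∎

We use three consequences of these remarks.

1. If $\Lambda\cap\Lambda'$ has index $\ell^{O(1)}$ in both $\Lambda$ and $\Lambda'$, then the sums $\sum_\theta\|f_\theta\|_p^p$ over the cosets of the two lattices agree up to a factor $\ell^{O(1)}$. To see this, pass through the common refinement.
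2. Decoupling inequalities are invariant under invertible affine maps of frequency space.
3. By Fubini's theorem, a decoupling inequality for sets $\theta$ implies the same inequality for the cylinders $\theta\times\mathbb K^{m'}$.

## 4. The paraboloid and its rescaling

Let $\mathcal Q_d(b)$ be the set of forms $Q(z)=z^TGz$ on $\mathbb K^d$, where $G$ is symmetric, has entries in $\mathcal O$, and satisfies $|\det G|\ge\ell^{-b}$. Write $\langle z,z'\rangle=z^TGz'$ and
$$\mathcal N_k=\{(z,\tau)\in\mathcal O^d\times\mathbb K:\ |\tau-Q(z)|\le\ell^{-2k}\}.$$

Let $\mathcal P_r$ be the partition of $\mathcal O^d$ into balls of radius $\ell^{-r}$, which we call caps. For a cap $\beta$, let $f_\beta$ be the Fourier restriction of $f$ to $\beta\times\mathbb K$. With $\sigma=\frac12-\frac1p$, define
$$\|f\|_{p,r}=\ell^{d\sigma r}\Big(\sum_{\beta\in\mathcal P_r}\|f_\beta\|_p^p\Big)^{1/p}.$$

**Theorem 4.1.** *Let $2\le p\le2+\frac4d$ and $Q\in\mathcal Q_d(b)$. If $\hat f$ is supported in $\mathcal N_k$, then*
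$$\|f\|_p\le\ell^{A+\epsilon k}\|f\|_{p,k},\qquad A=A(d,b,\epsilon).$$

**Remark 4.2.** The theorem implies the same bound, with a larger $A$, when $\hat f$ is supported in $\{|z|\le\ell^{O(1)},\ |\tau-Q(z)|\le\ell^{O(1)-2k}\}$. The sum is then over all balls of radius $\ell^{-k}$. Indeed, split into unit balls, translate each of them, apply the theorem with $k-O(1)$, and use Lemma 3.1.

For $\beta\in\mathcal P_r$ with center $c$, the part of $\mathcal N_r$ above $\beta$ is the lattice coset
$$|z-c|\le\ell^{-r},\qquad|\tau-Q(c)-2\langle c,z-c\rangle|\le\ell^{-2r}.\tag{4.1}$$
The projections onto these cosets are contractions on every $L^p$. By interpolation with $p=2$, it therefore suffices to prove Theorem 4.1 for $p=2+\frac4d$. We fix this value until the end of Section 7. We argue by induction on $d$; in dimension zero there is nothing to prove.

Let $D(k)$ be the best constant in $\|f\|_p\le D(k)\|f\|_{p,k}$, for $\hat f$ supported in $\mathcal N_k$. Lemma 3.1 gives $D(k)\le\ell^{d\sigma k}$. For $r\le k$, the map
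$$(z,\tau)\mapsto\big(\ell^{-r}(z-c),\ \ell^{-2r}(\tau-Q(c)-2\langle c,z-c\rangle)\big)$$
takes the part of $\mathcal N_k$ above $\beta$ onto $\mathcal N_{k-r}$, with the same form $Q$. Hence
$$\|f\|_{p,r}\le D(k-r)\|f\|_{p,k}.\tag{4.2}$$

It follows that $\Delta(k)=\sup_{\ell,Q}\log_\ell D(k)$ is subadditive. Put $\eta=\lim_{k\to\infty}\Delta(k)/k$. We must show that $\eta\le0$.

## 5. From linear to multilinear estimates

Fix $j\ge1$. Caps $\alpha_0,\dots,\alpha_d\in\mathcal P_{2j}$ are *transverse* if
$$|\det(z_1-z_0,\dots,z_d-z_0)|\ge\ell^{-dj}\qquad\text{for all }z_i\in\alpha_i .$$

**Proposition 5.1.** *Let $k\ge2j$, and let $\hat f$ be supported in $\mathcal N_k$. Then*
$$\|f\|_p\le\ell^{A+\epsilon j}\|f\|_{p,j}+\ell^{O(j)}\max_{\text{transverse}}\Big\|\prod_{i=0}^d|f_{\alpha_i}|^{\frac1{d+1}}\Big\|_p ,$$
*where $A=A(d,b,\epsilon)$ does not depend on $j$.*

We first treat caps that lie near a hyperplane. The form may degenerate there, but only in one direction.

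**Lemma 5.2.** *Let $|\omega|=1$ and $H=\{z\in\mathcal O^d:|\omega\cdot(z-c)|\le\ell^{-j}\}$. If $\hat g$ is supported in the part of $\mathcal N_j$ above $H$, then $\|g\|_p\le\ell^{A+\epsilon j}\|g\|_{p,j}$, with $A=A(d,b,\epsilon)$.*

**Proof.** Put $w=G^{-1}\omega$, so that $|w|\le\ell^b$ and $\omega\cdot z=\langle w,z\rangle$. Choose a standard basis vector $y$ with $|\langle w,y\rangle|=1$. There are two cases.

- (a) If $|Q(w)|\ge1$, let $U=\mathbb Kw$.
- (b) If $|Q(w)|<1$, let $U=\mathbb Kw+\mathbb Ky$. The Gram determinant $Q(w)Q(y)-\langle w,y\rangle^2$ is a unit.

In both cases the Gram matrix of the given basis of $U$, and its inverse, have entries of size at most $\ell^{O(1)}$. So the orthogonal projection onto $U$ has norm at most $\ell^{O(1)}$.

Let $V=U^\perp$, and adjoin a basis of $V\cap\mathcal O^d$ to the basis of $U$. The resulting change of coordinates and its inverse have norm at most $\ell^{O(1)}$. Comparing Gram determinants shows that $Q|_V\in\mathcal Q_{\dim V}(O(1))$.

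Write $z=u+v$ with $u\in U$ and $v\in V$, so that $Q(z)=Q(u)+Q(v)$. The condition $z\in H$ confines $\langle w,u\rangle$ to a ball of radius $\ell^{-j}$. Therefore $u$ lies in $J$ balls of radius $\ell^{-j}$, where $J\le\ell^{O(1)}$ in case (a) and $J\le\ell^{j+O(1)}$ in case (b). Separate these balls by Lemma 3.1, at a cost of $J^{2\sigma}$.

On each ball, $Q(u)$ differs from an affine function of $u$ by at most $\ell^{O(1)-2j}$. After a shear, the corresponding part of $\hat g$ lies in the cylinder
$$|\tau-Q(v)|\le\ell^{O(1)-2j}.$$
The induction hypothesis and Remark 4.2 decouple it into balls of radius $\ell^{-j}$ in $v$, at a cost of $\ell^{A+\epsilon j+\sigma j\dim V}$.

Apart from the factor $\ell^{A+\epsilon j}$, the total cost is $\ell^{(d-1)\sigma j}$ in case (a) and $\ell^{2\sigma j+(d-2)\sigma j}$ in case (b). Both are at most $\ell^{d\sigma j}$. The boxes obtained are cosets of a lattice commensurable with $\ell^j\mathcal O^d$, with indices $\ell^{O(1)}$. We may therefore replace them by the caps in $\mathcal P_j$. ∎

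**Proof of Proposition 5.1.** Let $B\subset\mathbb K^{d+1}$ be a ball of radius $\ell^{2j}$. For $\alpha\in\mathcal P_{2j}$, the function $|f_\alpha|$ is constant on $B$. Let $m$ be the largest of these constants, attained at $\alpha_0$. Call $\alpha$ *significant* if $|f_\alpha|\ge\ell^{-2dj}m$ on $B$. The remaining caps contribute at most $m$ to $|f|$.

Let $\Gamma$ be the $\mathcal O$-module generated by the differences $c_\alpha-c_{\alpha_0}$ of centers of significant caps. By the elementary divisor theorem, one of the following holds.

*Case 1: $\Gamma\supset\ell^{j-1}\mathcal O^d$.* By Nakayama's lemma, $d$ of the generators form a basis of $\Gamma$. Let $\alpha_1,\dots,\alpha_d$ be the corresponding caps. Moving the centers inside their caps changes these generators by elements of $\ell\Gamma$, so they remain a basis. Thus $\alpha_0,\dots,\alpha_d$ are transverse, and on $B$
$$|f|\le\ell^{2dj}m\le\ell^{4dj}\prod_i|f_{\alpha_i}|^{\frac1{d+1}}.$$

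*Case 2: there is $\omega$ with $|\omega|=1$ and $|\omega\cdot\gamma|\le\ell^{-j}$ for all $\gamma\in\Gamma$.* Then all significant caps lie in a slab $H$ as in Lemma 5.2. On $B$ we have $|f|\le m+|g|$, where
$$g=1_B\sum_{\beta\in\mathcal P_j,\ \beta\subset H}f_\beta .$$
Multiplication by $1_B$ keeps the Fourier support inside $\mathcal N_j$ and above the same caps. Lemma 5.2 gives
$$\|g\|_p\le\ell^{A+\epsilon j+d\sigma j}\Big(\sum_{\beta\in\mathcal P_j}\|f_\beta\|_{L^p(B)}^p\Big)^{1/p}.$$
Moreover $m\le(\sum_\alpha|f_\alpha|^p)^{1/p}$, and by Lemma 3.1 the $L^p$ norm of this function is at most $\|f\|_{p,j}$.

Now take the $l^p$ norm over all balls $B$, and note that there are $\ell^{O(j)}$ transverse tuples. ∎

## 6. Proof of Theorem 4.1

We need the following form of the multilinear Kakeya inequality.

**Lemma 6.1.** *Let $\mathcal V_0,\dots,\mathcal V_d\subset\mathcal O^{d+1}$ satisfy $|\det(v_0,\dots,v_d)|\ge\ell^{-\kappa}$ for all $v_i\in\mathcal V_i$. Let $g_i$ be a finite sum of nonnegative functions. Assume that each summand is constant on balls of radius $\ell^r$ and invariant under $\{sv:|s|\le\ell^{2r}\}$ for some $v\in\mathcal V_i$. Then for each ball $B$ of radius $\ell^{2r}$,*
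$$\operatorname{avg}_B\prod_{i=0}^dg_i^{1/d}\le\ell^{A+\epsilon r}\prod_{i=0}^d(\operatorname{avg}_Bg_i)^{1/d},\qquad A=A(d,\kappa,\epsilon).$$

**Proof.** Fix an integer $L\ge1$, and split each $g_i$ according to the residue of $v$ modulo $\ell^L$. At a cost of $\ell^{(d+1)^2L}$, we may assume that all directions occurring in $g_i$ are congruent to a single $v_i\in\mathcal V_i$.

Let $g_i^{(u)}$ be the average of $g_i$ over balls of radius $\ell^u$. Suppose $r\le u<u'\le\min(u+L,2r)$. Then $g_i^{(u)}$ is invariant under $sv_i$ for $|s|\le\ell^{u'}$.

The lattice $\ell^{-u'}\sum_i\mathcal Ov_i$ has index at most $\ell^\kappa$ in the ball of radius $\ell^{u'}$ about the origin. On each of its cosets, the Loomis–Whitney inequality bounds the average of $\prod_i(g_i^{(u)})^{1/d}$ by $\prod_i(\ell^\kappa g_i^{(u')})^{1/d}$. Hence
$$\operatorname{avg}_B\prod_i(g_i^{(u)})^{1/d}\le\ell^{2\kappa}\operatorname{avg}_B\prod_i(g_i^{(u')})^{1/d}.$$
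It takes $\lceil r/L\rceil$ such steps to get from $u=r$ to $u=2r$. Choose $L\ge2\kappa/\epsilon$. ∎

Fix transverse caps $\alpha_0,\dots,\alpha_d\in\mathcal P_{2j}$ and a function $f$ with Fourier support in $\mathcal N_k$. Define
$$E_r(x)=\prod_{i=0}^d\big(\operatorname{avg}_{B(x,\ell^r)}|f_{\alpha_i}|^2\big)^{\frac1{2(d+1)}},\qquad M(r)=\|E_r\|_p .$$
Each $f_{\alpha_i}$ is constant on unit balls. So $M(0)$ is the multilinear term in Proposition 5.1, and
$$M(0)\le\ell^{\frac{d+1}2r}M(r).\tag{6.1}$$
Local orthogonality gives $E_k\le(\sum_{\theta\in\mathcal P_k}|f_\theta|^2)^{1/2}$. By Hölder's inequality,
$$M(k)\le\|f\|_{p,k}.\tag{6.2}$$

**Proposition 6.2.** *For $2j\le r\le k$,*
$$M(r)\le\ell^{A+\epsilon r}M(2r)^{1/2}\|f\|_{p,r}^{1/2},\qquad A=A(d,b,j,\epsilon).$$

**Proof.** Put $t=\frac{pd}{d+1}$. Since $p=2+\frac4d$, we have $t>2$ and $\frac1t=\frac12(\frac12+\frac1p)$. Let
$$g_i=\ell^{dr(\frac t2-1)}\sum_{\beta\in\mathcal P_r,\ \beta\subset\alpha_i}|f_\beta|^t .$$
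Each $|f_\beta|$ is constant on balls of radius $\ell^r$. By orthogonality and Hölder's inequality,
$$\operatorname{avg}_{B(x,\ell^r)}|f_{\alpha_i}|^2=\sum_{\beta\subset\alpha_i}|f_\beta(x)|^2\le g_i(x)^{2/t}.$$
Thus $E_r^p\le\prod_ig_i^{1/d}$.

By (4.1), $|f_\beta|$ is also invariant under $s(-2Gc_\beta,1)$ for $|s|\le\ell^{2r}$. If we choose one such direction from each $\alpha_i$, their determinant has absolute value at least $|2|^d\ell^{-b-dj}$. So Lemma 6.1 applies on each ball $B$ of radius $\ell^{2r}$.

Next, apply Hölder's inequality in the pair of variables $(\beta,x)$, followed by orthogonality on $B$. This gives
$$(\operatorname{avg}_Bg_i)^{1/t}\le\big(\operatorname{avg}_B|f_{\alpha_i}|^2\big)^{1/4}h(B)^{1/2},$$
where
$$h(B)=\ell^{d\sigma r}\Big(\sum_{\beta\in\mathcal P_r}\operatorname{avg}_B|f_\beta|^p\Big)^{1/p}.$$
The function $E_{2r}$ is constant on $B$, and we obtain
$$\operatorname{avg}_BE_r^p\le\ell^{A+\epsilon r}E_{2r}^{p/2}\,h(B)^{p/2}.$$
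Multiply by the measure of $B$, sum over $B$, and apply the Cauchy–Schwarz inequality. ∎

We can now finish the proof of Theorem 4.1. Suppose that $\eta>0$. For each $\epsilon>0$ we have $D(k)\le\ell^{(\eta+\epsilon)k+O(1)}$, uniformly in $\ell$ and $Q$. Choose the parameters in this order.

1. Take an integer $s$ with $\eta s\ge d+5$.
2. Let $A_0$ be the constant of Proposition 5.1 for $\epsilon=\eta/2$. Take a positive multiple $j$ of $2^s$ with $A_0\le\eta j/4$.
3. Put $\epsilon=2^{-s-1}$.

Let $k\ge2^{s+1}j$ be a multiple of $j$, set $r=2^{-s}k$, and normalize $\|f\|_{p,k}=1$. Apply Proposition 6.2 at the scales $r,2r,\dots,2^{s-1}r$. Together with (6.2) and (4.2), this gives
$$M(r)\le\ell^{O(1)+\epsilon k}\prod_{i=0}^{s-1}D(k-2^ir)^{2^{-i-1}}.$$
Since $\sum_{i=0}^{s-1}2^{-i-1}(k-2^ir)\le k-\frac{sr}2$, inequality (6.1) yields
$$\log_\ell M(0)\le\eta k-\frac{\eta s-d-1}{2}\,r+2\epsilon k+O(1)\le(\eta-2^{-s})k+O(1).$$

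Put $\eta_1=\max(\frac34\eta,\ \eta-2^{-s})$, so that $\eta_1<\eta$. Proposition 5.1 and (4.2) give
$$D(k)\le\ell^{\eta_1j}D(k-j)+\ell^{\eta_1k+O(1)}.$$
Iterating along the multiples of $j$, we find that $D(k)\le k\,\ell^{\eta_1k+O(1)}$. Hence
$$\Delta(k)\le\eta_1k+\log_2k+O(1)$$
for these $k$, which contradicts the definition of $\eta$. ∎

## 7. Extension to the cone

Let $Q\in\mathcal Q_d(b)$ and
$$\mathcal C_k=\{(u,z,v)\in\mathbb K\times\mathcal O^d\times\mathbb K:\ |u|=1,\ |uv-Q(z)|\le\ell^{-2k}\}.$$
In this section $f_\beta$ denotes the Fourier restriction of $f$ to the *sector* $\{z/u\in\beta\}$. For $c\in\mathcal O^d$, the linear map
$$L_c(u,z,v)=\big(u,\ z-cu,\ v-2\langle c,z\rangle+Q(c)u\big)$$
preserves both $u$ and $uv-Q(z)$. It translates $z/u$ by $-c$.

**Theorem 7.1.** *Let $p=2+\frac4d$. If $\hat f$ is supported in $\mathcal C_k$, then*
$$\|f\|_p\le\ell^{A+(d\sigma+\epsilon)k}\Big(\sum_{\theta\in\mathcal P_k}\|f_\theta\|_p^p\Big)^{1/p},\qquad A=A(d,b,\epsilon).$$

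**Proof.** Let $A_1$ be the constant of Theorem 4.1, and fix a positive integer $\nu\ge A_1/\epsilon$. Split $f$ according to the residue of $u$ modulo $\ell^{2\nu}$. The splitting does not increase any $\|f_\theta\|_p$. So at a cost of $\ell^{2\nu}$ we may assume that $|u-u_0|\le\ell^{-2\nu}$ on the support of $\hat f$.

Let $\beta\in\mathcal P_r$, with $r+\nu\le k$. After applying $L_c$, we may assume that $\beta$ is centered at $0$. On the support of $\widehat{f_\beta}$ we then have $|z|\le\ell^{-r}$ and $|v|\le\ell^{-2r}$. Therefore
$$|u_0v-Q(z)|\le\ell^{-2r-2\nu},\qquad|z/u-z/u_0|\le\ell^{-r-2\nu}.$$
The first inequality places $(\ell^{-r}z,\ell^{-2r}u_0v)$ in $\mathcal N_\nu$. The second shows that balls of radius $\ell^{-r-\nu}$ in the variable $z$ cut out exactly the sectors of that radius. Theorem 4.1, applied to the cylinder in the $u$ direction, gives
$$\|f_\beta\|_p\le\ell^{(d\sigma+2\epsilon)\nu}\Big(\sum_{\beta'\in\mathcal P_{r+\nu},\ \beta'\subset\beta}\|f_{\beta'}\|_p^p\Big)^{1/p}.$$

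Use this for $r=0,\nu,2\nu,\dots$. Fewer than $\nu$ levels remain at the end, and the triangle inequality handles them at a cost of $\ell^{O(\nu)}$. Finally, rename $\epsilon$. ∎

## 8. Proof of Theorems 1.3 and 1.2

Take $d=n-2$. Then $p=p_n$, $\sigma=\frac1n$ and $d\sigma=\frac{n-2}{n}$. We treat one prime at a time.

**Proposition 8.1.** *Let $k\ge1$ and $\ell^{2k}\mid\lambda$, and let $X\subset\mathcal F_\lambda$ consist of primitive vectors. There is a partition of $X$ such that $\ell^{2k}$ divides $(\xi-\xi')\cdot(\xi-\xi')$ within each class $Y$, and*
$$\|F_X\|_p\le\ell^{A+(d\sigma+\epsilon)k}\Big(\sum_Y\|F_Y\|_p^p\Big)^{1/p},\qquad A=A(n,\epsilon).$$

**Proof.** At a cost of $\ell^{2n}$, we may assume that all points of $X$ are congruent modulo $\ell^2$ to some $\zeta\in X$. This settles the case $k=1$, so let $k\ge2$.

*Step 1: coordinates.* After permuting coordinates, write $\zeta=(\zeta_1,\bar\zeta)$ with $\zeta_1$ a unit in $\mathcal O$. Since $\ell^4\mid\lambda$, Hensel's lemma provides $\mu\in\mathcal O$ with
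$$\mu\equiv\zeta_1\pmod{\ell^2},\qquad\mu^2=\zeta_1^2-\lambda=-\bar\zeta\cdot\bar\zeta .$$
This is valid for $\ell=2$ as well.

As $\bar\zeta\cdot\bar\zeta$ is a unit, we have $\mathcal O^{n-1}=\mathcal O\bar\zeta\oplus Z$, where $Z$ is the orthogonal complement of $\bar\zeta$. Identify $Z$ with $\mathcal O^d$. The form $Q(z)=-z\cdot z$ on $Z$ then belongs to $\mathcal Q_d(0)$.

Write $\xi=(\xi_1,\ s\bar\zeta+z)$, and define a linear map $T\xi=(u,z,v)$ by
$$u=\frac{\xi_1+\mu s}{2},\qquad v=2(\xi_1-\mu s).$$
Then $\xi\cdot\xi=uv-Q(z)$ for every $\xi$. For $\xi\in X$ we have $s\equiv1\pmod{\ell^2}$, so $u$ is a unit. Hence $TX\subset\mathcal C_k$. Partition $X$ according to the sector $\theta\in\mathcal P_k$ containing $T\xi$.

*Step 2: divisibility.* Let $\xi,\xi'$ lie in the sector with center $c$. After applying $L_c$, their coordinates satisfy $|z|,|z'|\le\ell^{-k}$ and $|v|,|v'|\le\ell^{-2k}$. So
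$$(\xi-\xi')\cdot(\xi-\xi')=(u-u')(v-v')-Q(z-z')$$
is divisible by $\ell^{2k}$.

*Step 3: transfer to the torus.* Let $B\subset\mathbb K^n$ be the ball of radius $\ell^{2k}$ about $0$. For $x\in\mathbb T^n$ define
$$f^x(y)=1_B(y)\sum_{\xi\in X}a_\xi e(\xi\cdot x)\chi(T\xi\cdot y)=1_B(y)\,F_X\big(x+\{T^ty\}\big).$$
Its Fourier transform is supported within distance $\ell^{-2k}$ of $TX$, hence in $\mathcal C_k$. Its restriction to a sector is $1_B(y)F_Y(x+\{T^ty\})$, where $Y$ is the corresponding class.

Apply Theorem 7.1 to $f^x$, raise to the power $p$, and integrate over $x\in\mathbb T^n$. By translation invariance, $\int\|f^x\|_p^p\,dx$ equals the measure of $B$ times $\|F_X\|_p^p$, and the same holds for each class. The measure of $B$ cancels. ∎

**Proof of Theorem 1.3.** Write $q=\prod\ell^{k_\ell}$. Apply Proposition 8.1 for the first prime, then to each resulting class for the second prime, and so on. The constants multiply to $\operatorname{rad}(q)^Aq^{d\sigma+\epsilon}$. ∎

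**Proof of Theorem 1.2.** First let $X$ be the set of primitive points of $\mathcal F_\lambda$. Take the largest $q$ with $q^2\mid\lambda$, so that $\lambda/q^2\le\operatorname{rad}(\lambda)$.

Distinct points in a class $Y$ of Theorem 1.3 are at Euclidean distance at least $q$. Since they lie on a real sphere of radius $N$,
$$\#Y\le(3N/q)^n\le\operatorname{rad}(\lambda)^{O(1)}.$$
Consequently $\|F_Y\|_p^p\le\operatorname{rad}(\lambda)^{O(1)}\sum_{\xi\in Y}|a_\xi|^p$. Theorem 1.3 now gives the desired bound for $F_X$.

Every point of $\mathcal F_\lambda$ has the form $g\xi'$, with $g^2\mid\lambda$ and $\xi'\in\mathcal F_{\lambda/g^2}$ primitive. The map $x\mapsto gx$ preserves Haar measure on $\mathbb T^n$. So for each $g$ the primitive case applies to the corresponding part of $F$, the case $g^2=\lambda$ being trivial. There are $O_\epsilon(N^\epsilon)$ values of $g$, and the triangle inequality completes the proof. ∎

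**Remark 8.2.** The hypothesis on $\lambda$ enters because the iteration in Section 6 needs many scales at each prime. When $\lambda$ is squarefree, Theorem 1.3 says nothing.

The $l^p$ norm enters because every nondegenerate form in at least five variables over $\mathbb Q_\ell$ is isotropic. The paraboloid then contains lines, and the $l^2$ analogue of Theorem 4.1 is false; compare [Jo]. To reach Conjecture 1.1 by this route, one would have to use the positivity of $\xi\cdot\xi$ at intermediate scales. We use it only in the last step.
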